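\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\VC}{V_{\mathrm C}}
\newcommand{\UD}{U_{\mathrm D}}
\newcommand{\he}{h_{\mathrm{eff}}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Op}{\operatorname{Op}}

\title{Asymptotic Completeness for Elastic Scattering of $N$-Polaron Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ electrons in a polar crystal, described by the Fr\"ohlich
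Hamiltonian without cutoffs, with Coulomb coupling $U$ and electron-phonon
coupling $\alpha$. We prove that every state in the elastic energy range breaks
up into $N$ freely moving polarons, whose long-range interaction is the Coulomb
force with coupling constant $U-\sqrt2\alpha$. More precisely, the Dollard wave
operators exist and are complete. At weak coupling this holds for all
$U\geq\sqrt2\alpha$ and up to any prescribed fraction of the phonon energy. At
arbitrary coupling it holds in a window determined by the one-polaron spectrum if
$U$ is large, and near the bottom of the spectrum for all $U>\sqrt2\alpha$ above
the binding threshold. The number $N$ is arbitrary. The proof eliminates the
phonons exactly and solves the resulting $N$-body problem, whose kinetic energy
is not quadratic, by a monotonicity formula.
\end{abstract}

\section{Introduction}

An electron in an ionic crystal polarizes the lattice and travels together with
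this polarization as a polaron. In Fr\"ohlich's model, $N$ such electrons repel
each other with Coulomb coupling $U$, and they attract each other through their
coupling $\alpha$ to the optical phonons. Griesemer and M{\o}ller \cite{GM} found
that the minimal energy $E_N$ is governed by the difference
\[
   \beta:=U-\sqrt2\alpha ,
\]
which is positive in real crystals. For $\beta<0$ the system collapses. Frank,
Lieb, Seiringer and Thomas \cite{FLST} then proved that $E_N\geq-CN$ for
$\beta>0$, and that there is no binding, $E_N=NE_1$, once $U$ exceeds a
threshold depending only on $\alpha$.

These static results suggest that unbound polarons are particles with a
renormalized kinetic energy which repel each other by the potential $\beta/r$.
The mathematical form of this statement is asymptotic completeness. In this paper
we prove it, for every $N$, at energies where the scattering is elastic.

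We first define the model. Let $\cF$ be the bosonic Fock space over $L^2(\RR^3)$,
with vacuum $\Omega_0$, number operator $\cN$ and momentum operator $P_f$. Put
$\cH_0=L^2(\RR^{3N})$ and $\cH=\cH_0\otimes\cF$. In the units of \cite{GM},
\[
  H_N=\sum_{j=1}^N\big[\tfrac12p_j^2+\Phi(v_{x_j})\big]+\cN+U\VC(X),
  \qquad \VC(X)=\sum_{i<j}\frac1{|x_i-x_j|}.
\]
Here $X=(x_1,\dots,x_N)$, $p=-i\nabla_X$, $\Phi(v)=a(v)+a^*(v)$ and
$v_x=v(\cdot-x)$. The function $v(y)=c\sqrt\alpha\,|y|^{-2}$ has the Fourier
transform $\sqrt\alpha/(2^{3/4}\pi|k|)$, so that
\begin{equation}\label{vv}
   2\la v_x,v_{x'}\ra=\sqrt2\alpha\,|x-x'|^{-1}.
\end{equation}
The operator $a(v_{x_j})(1+p_j^2)^{-1/2}(1+\cN)^{-1/2}$ is bounded, and
$a(v_{x_j})$ is infinitesimally form bounded by $p_j^2+\cN$ \cite{LY,FS}. Thus
$H_N$ is defined as a form sum. We impose no statistics. The operators in our
theorems commute with permutations of the electrons, so the results restrict to
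fermions with any number of spin states.

The operator $H_1$ is the direct integral of
$H(P)=\frac12(P-P_f)^2+\Phi(v)+\cN$. The essential spectrum of $H(P)$ is
$[E_1+1,\infty)$, and $E(P):=\inf\sigma(H(P))$ is a simple eigenvalue whenever it
lies below $E_1+1$ \cite{Mo,LMM,Mi}. Moreover, $E$ is non-decreasing in $|P|$ and
has a strict, non-degenerate minimum $E_1$ at $P=0$ \cite{Po}. Put $e=E-E_1$. Let
$\delta_*(\alpha)$ be the supremum of all $\delta<1$ with the following property:
\begin{quote}
if $e(P)\leq\delta$, then $e''(P)>0$ and $E(P)$ is the only point of
$\sigma(H(P))$ in $(-\infty,E_1+\delta]$.
\end{quote}
By the facts just quoted, $\delta_*(\alpha)>0$ for all $\alpha$. By analytic
perturbation theory, $\delta_*(\alpha)$ tends to the phonon energy $1$ as
$\alpha\to0$.

On the ball $\{e<\delta_*\}$ we choose normalized ground states $\psi(P)$ that
depend smoothly on $P$. The polaron with wave function $\varphi$ is
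\begin{equation}\label{J1}
  (\cJ_1\varphi)(x)=(2\pi)^{-3/2}\int e^{ix\cdot(P-P_f)}\psi(P)\,\hat\varphi(P)\,dP .
\end{equation}
Let $I:\cF^{\otimes N}\to\cF$ be the second quantization of
$(b_1,\dots,b_N)\mapsto\sum_jb_j$. It places $N$ phonon clouds in the same Fock
space, and $\cJ:=I\cJ_1^{\otimes N}$ turns an $N$-particle wave function into a
state of $N$ polarons. The kinetic energy of these polarons is
$T(p)=\sum_je(p_j)$. Their Dollard dynamics \cite{Do} is
\[
  \UD(t)=\exp\big(-itT(p)-i\beta\,\mathrm{sgn}(t)\ln|t|\;\VC(\nabla T(p))\big).
\]
Finally, let $U_c=\inf\{U\geq0: H_N\geq NE_1\text{ on }\cH\}$ be the binding
threshold. By \cite{FLST} it is bounded uniformly in $N$. Our main result is the
following.

\begin{theorem}\label{main}
Let $N\geq2$ and assume one of the following conditions, where $\alpha_0$, $U_0$
and $\delta_0$ are suitable positive constants.
\begin{enumerate}
\item[(a)] $0<\delta<1$, $\alpha\leq\alpha_0(N,\delta)$, and $U\geq\sqrt2\alpha$.
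\item[(b)] $\alpha$ is arbitrary, $0<\delta<\delta_*(\alpha)$, and
$U\geq U_0(N,\alpha,\delta)$.
\item[(c)] $\alpha$ is arbitrary, $U>\max\{U_c,\sqrt2\alpha\}$, and
$0<\delta\leq\delta_0(N,\alpha,U)$.
\end{enumerate}
Then the limits
\[
   \Omega_\pm\varphi=\lim_{t\to\pm\infty}e^{it(H_N-NE_1)}\cJ\,\UD(t)\varphi
\]
exist for all $\varphi\in\Ran1(T(p)<\delta)$. The operators $\Omega_\pm$ are
unitary from this space onto $\Ran1(H_N<NE_1+\delta)$, and
$H_N\Omega_\pm=\Omega_\pm(NE_1+T(p))$.
\end{theorem}

In particular, the spectrum of $H_N$ below $NE_1+\delta$ is absolutely continuous,
and the scattering operator $\Omega_+^*\Omega_-$ is unitary. The limits cease to
exist if $\beta$ is replaced by another number in $\UD(t)$, because
$e^{is\VC(\nabla T(p))}\varphi$ has no limit as $s\to\pm\infty$ unless
$\varphi=0$. Hence the effective coupling of \cite{GM} is exactly the one seen in
scattering, with no corrections of higher order in $\alpha$.

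The first half of the proof is an exact elimination of the phonons. Let
$r(X)=\min_{i<j}|x_i-x_j|$, and let $e$ be extended from a neighborhood of
$\{e\leq\delta\}$ to a convex function on $\RR^3$, as in Section~\ref{sec2}.

\begin{theorem}\label{reduction}
Under the assumptions of Theorem~\ref{main} there is a bounded, self-adjoint,
translation invariant operator $W$ on $\cH_0$, with $r^sW$ bounded for all
$0\leq s<2$, such that the parts of
\[
   H_N-NE_1\qquad\text{and}\qquad \he:=T(p)+\beta\VC+W
\]
with spectrum in $(-\infty,\delta)$ are unitarily equivalent.
\end{theorem}

To prove this we show that a dressed version of $\cJ$ intertwines the two dynamics
up to short-range errors. We then deform its range so that it contains the
low-energy subspace exactly. The latter step is modelled on adiabatic perturbation
theory, cf.\ \cite{Te}.

The completeness theorems for $N$-body Schr\"odinger operators
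\cite{La,SS,Gr,De} do not apply to $\he$, since they need a quadratic kinetic
energy. Instead we use the observable
\[
   t\he-\tfrac12(X\cdot p+p\cdot X)+tL(X/t),
\]
where $L$ is the Legendre transform of $T$. Convexity of $T$ makes it both
positive and decreasing, up to small errors. For $T=p^2/2$ this is a version of
the pseudo-conformal law of Ginibre and Velo \cite{GV}. It forces all distances
between the polarons to grow almost linearly, and completeness follows.

For particles coupled to a quantized field, asymptotic completeness was proved by
Derezi\'nski and G\'erard \cite{DG} for confined particles and massive bosons. In
translation invariant models it was proved by Fr\"ohlich, Griesemer and Schlein
\cite{FGS} for Compton scattering, and by Dybalski and M{\o}ller \cite{DM} for the
scattering of one boson, including the polaron with an ultraviolet cutoff. Both
of these works treat a single electron. For several dressed particles, scattering
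states have been constructed in Nelson type models \cite{Al,DP}, but we know of
no completeness theorem for the Fr\"ohlich model with $N\geq2$. The map $I$ and the
partition of unity in Fock space used below are taken from \cite{DG}.

We do not treat energies at which phonons can be emitted, nor channels containing
bound multipolarons. The constants $\alpha_0$, $U_0$ and $\delta_0$ depend on $N$.

\section{Elimination of the phonons}\label{sec2}

In this section we prove Theorem~\ref{reduction}, together with a smallness
property of $W$.

We begin with an infrared version of the Gross--Nelson transformation \cite{Ne}.
Write $v=u+f$, where $u$ is $v$ times a smooth radial function that is supported
in the unit ball and equals one near the origin. Then $f\in L^2$ is smooth and
$|\nabla f(y)|\leq C\la y\ra^{-3}$. Let
$G=\exp\sum_j(a^*(f_{x_j})-a(f_{x_j}))$ and $h=G(H_N-NE_1)G^*$. Using \eqref{vv}
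we find
\begin{equation}\label{h}
  h=\sum_{j=1}^N\big[\tfrac12(p_j+A(x_j))^2+\Phi(u_{x_j})+c_\alpha\big]
    +\cN+\beta\VC+V_0 .
\end{equation}
Here $A(x)=ia^*(\nabla_xf_x)-ia(\nabla_xf_x)$, the constant $c_\alpha$ is
independent of $N$, and $V_0=2\sum_{i<j}\la u_{x_i},u_{x_j}\ra$ satisfies
$0\leq V_0\leq C\alpha r^{-1}1(r\leq2)$. For $N=1$ we denote \eqref{h} by
$h^{(1)}$. Note that $h^{(1)}\geq0$.

Fix $\delta<\delta'<\delta''<\delta_*$. In case (c) we fix $\delta'$ and
$\delta''$ first and choose $\delta$ last. Let $\vartheta\in
C_0^\infty(\{e<\delta_*\})$ equal one on $\{e\leq\delta''\}$. Define $J_1$ by
\eqref{J1} with $\psi(P)$ replaced by
\[
   \vartheta(P)e^{a^*(f)-a(f)}\psi(P)+(1-\vartheta(P))\Omega_0,
\]
and put $J=IJ_1^{\otimes N}$. Outside $\{e\leq\delta''\}$ we redefine $e$ so that
it is smooth and radial, equals $c_1P^2+c_2$ for large $P$, and satisfies
\begin{equation}\label{mu}
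    0<2\mu_-\leq e''\leq2\mu_+ .
\end{equation}
In case (a) we take $\vartheta$ independent of $\alpha$, choose
$\la\Omega_0,\psi(P)\ra>0$, and use $\vartheta e+(1-\vartheta)P^2/2$ as the new
$e$. Then $\mu_\pm\to\frac12$ as $\alpha\to0$.

Let $h_0=T(p)+\beta\VC$. Let $\zeta\in C_0^\infty(\{e<\delta''\};[0,1])$ equal one
on $\{e\leq\delta'\}$, and put
\[
   K=(J_1\zeta(p))^{\otimes N},\qquad J^\flat=IK .
\]
By construction $h^{(1)}J_1\zeta(p)=J_1\zeta(p)e(p)$.

We need a convenient class of error terms. Let $D=\frac12(X\cdot p+p\cdot X)$. On
$\cH$ we add to $D$ the generator of dilations of the phonon positions. A bounded
operator between the spaces $\cH_0$, $\cH$ and their direct sums is called
\emph{regular} if all its iterated commutators with $X$ and $D$ are bounded. Let
$1_n$ be the characteristic function of the unit cube at $n\in\mathbb Z^{3N}$, and
\[
    w_0=\la r\ra^{-5/2}+\beta\la r\ra^{-2},\qquad w=\min\{1,w_0\}.
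\]
For regular operators $a,b$ we write
\[
   a\equiv b\quad\text{if}\quad\|1_n(a-b)\|\leq C_\theta\,w(n)^\theta
   \quad\text{for all $n$ and all }\theta<1 .
\]
By Lemma~\ref{calculus} this relation is compatible with products, adjoints and
smooth functions. By Lemma~\ref{regular} the operators $J$ and $J^\flat$ are
regular, and so are smooth functions of $h$ and $h_0$ that are constant near
$+\infty$. \emph{For fixed cutoff functions, the bounds implicit in these notions
will be uniform in $\beta\geq0$, and in case (a) also in small $\alpha$.}

\begin{lemma}\label{cloud}
Let $b$ be $u$ or a component of $\nabla f$, and let $s<3$. Then
\[
  \sup_{c\in\RR^3}\big\|\la x-c\ra^s\,a(b_c)J_1\zeta(p)\big\|<\infty .
\]
\end{lemma}

\begin{proof}
We have $a(b_c)h^{(1)}=(h^{(1)}+1)a(b_c)+\sigma$, where
\[
 \sigma=\la b_c,u_x\ra+\tfrac12\big(\gamma\cdot(p+A)+(p+A)\cdot\gamma\big),
 \qquad\gamma=i\la b_c,\nabla_xf_x\ra .
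\]
The functions $\gamma$, $\nabla\gamma$ and $\la b_c,u_x\ra$ are
$O(\la x-c\ra^{-s})$, except that $\la u_c,u_x\ra$ has a Coulomb singularity at
$x=c$. By Hardy's inequality, $\la x-c\ra^s\sigma J_1\zeta(p)$ is therefore bounded
uniformly in $c$. The operator $B=a(b_c)J_1\zeta(p)$ solves
$(h^{(1)}+1)B-Be(p)=-\sigma J_1\zeta(p)$. Since $e<\delta''<1$ on $\supp\zeta$,
\[
   B=-\int_0^\infty e^{-t(h^{(1)}+1)}\sigma J_1\zeta(p)\,e^{te(p)}\,dt .
\]
For $b=u$ one mollifies $b$ first. Now let $\rho=s\ln(R+|x-c|)$. Then
$\mathrm{Re}\,e^\rho h^{(1)}e^{-\rho}\geq-s^2/(2R^2)$, and hence
$\|e^\rho e^{-th^{(1)}}e^{-\rho}\|\leq e^{ts^2/(2R^2)}$. For large $R$ the integral
converges with the weight $e^\rho$ inserted.
\end{proof}

\begin{proposition}\label{intertwine}
Let $F$ and $\chi$ be smooth, with $F$ constant near $+\infty$ and
$\supp\chi\subset(-\infty,\delta')$. Then
\[
   F(h)J^\flat\equiv J^\flat F(h_0),\qquad(1-\zeta(p_j))\chi(h_0)\equiv0 .
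\]
In particular $J\chi(h_0)\equiv J^\flat\chi(h_0)$.
\end{proposition}

\begin{proof}
A superscript $(j)$ will indicate that an operator acts in the $j$-th factor of
$\cF^{\otimes N}$. We have $a(b)I=I\sum_ja^{(j)}(b)$,
$\cN I=I\sum_j\cN^{(j)}$, and $a^*(b)I=Ia^{*(i)}(b)$ for every $i$. Put
$\pi_i=p_i+A^{(i)}(x_i)$ and $d_i=-i\sum_{j\neq i}a^{(j)}(\nabla_{x_i}f_{x_i})$. Then
$(p_i+A(x_i))I=I(\pi_i+d_i)$, and therefore
\begin{align}
  hJ^\flat-J^\flat h_0&=IRK+V_0J^\flat+\beta(\VC J^\flat-J^\flat\VC),\label{error}\\
  R&=\sum_i\Big[\tfrac12(\pi_i\cdot d_i+d_i\cdot\pi_i+d_i^2)
       +\sum_{j\neq i}a^{(j)}(u_{x_i})\Big].\nonumber
\end{align}
With $\Lambda=(1+p^2)^{1/2}$ we claim that
\begin{equation}\label{raw}
   \|1_n\Lambda^{-1}(hJ^\flat-J^\flat h_0)\Lambda^{-1}\|\leq Cw_0(n).
\end{equation}

Write $RK=R_0+\sum_ip_i\cdot R_i$ with $R_i=\frac12d_iK$. In every term of $R_0$
and $R_i$ an operator $a^{(j)}(b_{x_i})$, $j\neq i$, acts directly on the $j$-th
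factor of $K$. Lemma~\ref{cloud} with $c=x_i$ bounds the result by
$C\la r(n)\ra^{-s}$ on the cube $n$. By Lemma~\ref{regular} and the bound on
$a(v_x)$ from the introduction, which also holds for $u$, the same result is
bounded after multiplication by any exponential of $\sum_j\cN^{(j)}$. By
H\"older's inequality we may have both the exponential weight and the decay
$\la r(n)\ra^{-5/2}$. The weight controls $I$ and the remaining field operators.
Since $\Lambda^{-1}$ and $\Lambda^{-1}p_i$ are regular, this proves \eqref{raw} for
the term $IRK$.

Next, split $\VC$ into a smooth part, whose gradient is $O(\la r\ra^{-2})$, and a
part supported in $\{r\leq1\}$. The commutator of the smooth part with $J^\flat$ is
$O(\la r(n)\ra^{-2})$ on the cube $n$, by Lemma~\ref{calculus}(i). The singular
part and $V_0$ are supported in $\{r\leq2\}$ and are bounded relative to
$\Lambda$, and $\Lambda J^\flat$ is bounded. This proves \eqref{raw}. The first
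assertion follows from \eqref{raw}, the resolvent identity, Lemma~\ref{regular}(i)
and the Helffer--Sj\"ostrand formula.

For the second assertion choose $0\leq\zeta'\in C_0^\infty(\{e<\delta'\})$ with
$\inf(e+\zeta')>\sup\supp\chi$, and let $h'=h_0+\zeta'(p_j)$. Then $\chi(h')=0$.
Since $(1-\zeta)\zeta'=0$,
\begin{multline*}
 (1-\zeta(p_j))\big[(h_0-z)^{-1}-(h'-z)^{-1}\big]\\
 =(h'-z)^{-1}\beta[\zeta(p_j),\VC](h'-z)^{-1}\zeta'(p_j)(h_0-z)^{-1}.
\end{multline*}
The commutator is estimated as before, and we use the Helffer--Sj\"ostrand formula
again.
\end{proof}

In cases (b) and (c) we also need to know that distant electrons of low energy
are polarons. Call a bounded sequence of vectors $\psi_\ell$ \emph{separated} if
$\|w^{2/5}\psi_\ell\|\to0$. Here $\beta$ may depend on $\ell$. For such a sequence
$1(r\leq R)\psi_\ell\to0$ for every $R$. Regular operators map separated sequences
to separated sequences, and operators $a\equiv0$ map them to null sequences.

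By a \emph{cutoff} we mean a smooth non-increasing function
$\chi:\RR\to[0,1]$ that equals one in a neighborhood of $(-\infty,0]$, is supported
in $(-\infty,\delta')$, and for which $\bar\chi=(1-\chi^2)^{1/2}$ is smooth. We
write $g\prec\chi$ if $\chi=1$ near $\supp g$.

\begin{lemma}\label{separated}
Let $g$ be a cutoff.
\begin{enumerate}
\item[(i)] If $\varphi_\ell\in\cH_0$ is separated and
$(1-g(h_0))\varphi_\ell\to0$, then $(J^*J-1)\varphi_\ell\to0$.
\item[(ii)] If $\psi_\ell=g(h)\psi_\ell$ is separated, then
$\psi_\ell-J\varphi_\ell\to0$ for some sequence $\varphi_\ell$ as in (i).
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta\in C_0^\infty(\{|y|<2\};[0,1])$ equal one on the unit ball, with
$(1-\eta^2)^{1/2}$ smooth. On $\{r\geq4R\}$ put $\eta_j(y)=\eta((y-x_j)/R)$ and
$\eta_0=(1-\sum_j\eta_j^2)^{1/2}$. Let
$\Gamma_R:\cF\to\cF^{\otimes N}\otimes\cF$ be the second quantization of the isometry
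$b\mapsto(\eta_1b,\dots,\eta_Nb,\eta_0b)$. If, for each $j$, the phonons in the
$j$-th factor of $\Psi\in\cF^{\otimes N}$ lie within distance $R$ of $x_j$, then
$\Gamma_RI\Psi=\Psi\otimes\Omega_0$. Restricting the cloud of $J_1$ to this
distance changes $J_1$ by $o(1)$ as $R\to\infty$, in operator norm and with any
exponential weight in $\cN$. Hence
\begin{equation}\label{GammaJ}
  \lim_{R\to\infty}\big\|1(r\geq4R)\big(\Gamma_RJ-J_1^{\otimes N}\otimes\Omega_0\big)\big\|=0 .
\end{equation}
Since $J_1^*J_1\zeta(p)=\zeta(p)$, part (i) follows from \eqref{GammaJ} and
Proposition~\ref{intertwine}.

For (ii) let $Y=J^\flat J^{\flat*}$. We first show that
\begin{equation}\label{HVZ}
   \liminf_{\ell\to\infty}\la\omega_\ell,(h+Y-\delta')\omega_\ell\ra\geq0
\end{equation}
for every separated sequence $\omega_\ell\in\Ran1(h\leq1)$. We localize in $X$ by
the IMS formula to the regions $\{r\leq8R\}$ and $\{r\geq4R\}$, with an error
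$O(R^{-2})$. The first region contributes at least $-o(1)$, because $h$ is bounded
below. In the second region we drop $\beta\VC+V_0\geq0$ and apply $\Gamma_R$. This
map intertwines $\Phi(u_{x_j})$ with $\Phi^{(j)}(u_{x_j})$. It intertwines
$p_j+A(x_j)$ with $\pi_j$ up to $O(R^{-1})(\cN+1)$, and $\|\cN\omega_\ell\|$ is
bounded. In view of \eqref{GammaJ}, it therefore suffices to show that
\[
   \sum_{j=1}^Nh^{(1)}_j+\cN^{(0)}+KK^*\otimes|\Omega_0\ra\la\Omega_0|\geq\delta',
\]
where $h_j^{(1)}$ is the copy of $h^{(1)}$ for the $j$-th electron and $\cN^{(0)}$
acts in the last factor. The terms on the left commute and are non-negative. By
the definition of $\delta_*$, the last one equals one wherever the sum of the
others is less than $\delta'$. This proves \eqref{HVZ}.

Let $\sup\supp g=\delta'-2\tau$. Let $\rho$ be smooth, equal to one near $0$, and
supported in $(-\tau,\tau)$. By Proposition~\ref{intertwine},
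$[g(h),\rho(Y)]\equiv0$. Hence $\omega_\ell=g(h)\rho(Y)\psi_\ell$ differs from
$\rho(Y)\psi_\ell$ by $o(1)$, and
\[
 \la\omega_\ell,(h+Y)\omega_\ell\ra\leq(\delta'-\tau)\|\omega_\ell\|^2+o(1).
\]
By \eqref{HVZ}, $\omega_\ell\to0$. Thus $\psi_\ell=J^\flat\varphi_\ell+o(1)$ with
$\varphi_\ell=J^{\flat*}Y^{-1}(1-\rho(Y))\psi_\ell$. This sequence is separated, and
Proposition~\ref{intertwine} gives $(1-g(h_0))\varphi_\ell\to0$ and
$(J-J^\flat)\varphi_\ell\to0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{reduction}}]
Let $g\prec g_1\prec\chi$ be cutoffs with $g=1$ on $(-\infty,\delta]$. Let $F$ be
smooth and non-decreasing, with $F(\lambda)=\lambda$ for $\lambda\leq1$ and $F$
constant for $\lambda\geq2$. Let $F_1$ be smooth, equal to $F$ on $\supp\bar\chi$,
and everywhere larger than $\sup\supp g_1$. We work in $\cH\oplus\cH_0$ and define
\[
   \hat J\varphi=\big(J\chi(h_0)\varphi,\ \bar\chi(h_0)\varphi\big),\qquad
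   \hat F=F(h)\oplus F_1(h_0).
\]
Then $\hat g:=g(\hat F)=g(h)\oplus0$, and likewise for $\hat g_1:=g_1(\hat F)$. By
Proposition~\ref{intertwine},
\begin{equation}\label{FJ}
    \hat F\hat J\equiv\hat JF(h_0).
\end{equation}

\emph{Step 1.} Let $\Pi$ be the orthogonal projection onto the closure of
$\Ran\hat J$. We show that the parameters can be chosen so that
\begin{equation}\label{small}
   \|\hat J^*\hat J-1\|\leq\tfrac12,\qquad\|(1-\Pi)\hat g_1\|\leq\tfrac1{10}.
\end{equation}

In case (a) we compare with $\alpha=0$ at the same $\beta$. As $\alpha\to0$, the
forms $h$ and $h_0$ change by $o(1)(1+p^2+\cN)$ and $o(1)(1+p^2)$, respectively,
and $J$ converges in norm to $\varphi\mapsto\varphi\otimes\Omega_0$. For $\alpha=0$
we have $h=h_0+\cN$. Then both norms in \eqref{small} vanish, because $\delta'<1$,
and \eqref{FJ} is an equality. Hence these two norms and
$\|\hat F\hat J-\hat JF(h_0)\|$ tend to zero as $\alpha\to0$, uniformly in
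$\beta\geq0$.

In the other two cases we use Lemma~\ref{separated}. Note that
$\hat J^*\hat J-1=\chi(h_0)(J^*J-1)\chi(h_0)$. Also, if the cutoff in
Lemma~\ref{separated}(ii) is $g_2\prec\chi$, then
$(\psi_\ell,0)-\hat J\varphi_\ell\to0$.

In case (b) we have
\begin{equation}\label{largebeta}
    w^{4/5}\leq w^{1/2}\leq C\beta^{-1/2}\cdot\beta\VC\qquad(\beta\geq1),
\end{equation}
and $\beta\VC$ is bounded by $h_0$ and by $h+C$. Thus unit vectors in
$\Ran\chi(h_0)$ or in $\Ran g_1(h)$ form separated sequences as $\beta\to\infty$.
This gives \eqref{small} for large $U$.

In case (c) we have $h_0\geq\beta\VC$, $h\geq(U-U_c)\VC$ and $w^{4/5}\leq C\VC$.
Thus unit vectors whose energy tends to zero are separated. We obtain the first
bound in \eqref{small} by choosing $\sup\supp\chi$ small. We then fix
$g_2\prec\chi$ and obtain the second bound by choosing $\sup\supp g_1$ small.
Finally we choose $g$, and require $\delta$ to be so small that $g=1$ on
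$(-\infty,\delta]$.

\emph{Step 2.} By \eqref{FJ}, $[\hat J^*\hat J,F(h_0)]\equiv0$. Hence the isometry
$\hat J_1=\hat J(\hat J^*\hat J)^{-1/2}$ also satisfies \eqref{FJ}, and
$\Pi=\hat J_1\hat J_1^*$ satisfies $[\Pi,\hat F]\equiv0$. Since $gg_1=g$, it follows
that
\[
    (1-\Pi)\hat g\,\big(1-(1-\Pi)\hat g_1\big)\equiv0 .
\]
By \eqref{small} the last factor has a regular inverse, so $(1-\Pi)\hat g\equiv0$.
The operator
\[
    B=1-(1-\hat g)(1-\Pi)(1-\hat g)
\]
therefore satisfies $B\equiv\Pi$ and $\|B-\Pi\|\leq\frac3{10}$. Its spectral
projection $\Pi'=1(B>\frac12)$ is a smooth function of $B$. Hence $\Pi'\equiv\Pi$
and $\|\Pi'-\Pi\|<1$. It follows that
\[
    Z=\Pi'\hat J_1(\hat J_1^*\Pi'\hat J_1)^{-1/2}
\]
is an isometry from $\cH_0$ onto $\Ran\Pi'$, and that $Z\equiv\hat J_1$. We define
\[
    W=Z^*\hat FZ-F(h_0).
\]
Then $W\equiv0$, which implies the asserted decay. Like all its constituents, $W$
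is invariant under translations and permutations.

\emph{Step 3.} Let $\mathcal L=\Ran1(\hat F<\delta)=\Ran1(h<\delta)\oplus0$. On
$\mathcal L$ we have $\hat g=1$ and hence $B=1$. Thus
$\mathcal L\subset\Ran Z$. Since $\mathcal L$ reduces $\hat F$ and
$\hat F\geq\delta$ on $\mathcal L^\perp$, the map $Z$ is a unitary equivalence
between the parts of $Z^*\hat FZ$ and $h$ below $\delta$.

Let $\mathcal M=\Ran1(h_0\geq\delta')$. On $\mathcal M$ we have
$Z\varphi=\hat J\varphi=(0,\varphi)$, so $W=0$ there, and both $\he$ and
$Z^*\hat FZ$ are at least $\delta'$ on $\mathcal M$. On $\mathcal M^\perp$ we have
$F(h_0)=h_0$, so $\he=Z^*\hat FZ$. Hence these two operators have the same part
below $\delta$, and the theorem follows. We also note that
\begin{equation}\label{lowmom}
   \Ran1(\he<\delta)\subset\Ran1(h_0<\delta').
\end{equation}
\end{proof}

Let $C_W$ be the largest of the norms $\|w^{-2/5}bw^{-2/5}\|$, where $b$ is $W$,
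$[W,D]$ or a component of $[W,X]$. It is finite by Lemma~\ref{calculus}(iii).

\begin{proposition}\label{Wsmall}
Given $\eps>0$, the constants $\alpha_0$, $U_0$, $\delta_0$ can be chosen so that,
for all $\varphi\in\Ran1(\he<\delta)$,
\[
  C_W\|w^{2/5}\varphi\|^2\leq\eps\big\la\varphi,(\la r\ra^{-2}+\beta\VC)\varphi\big\ra,
\]
while $C_W$ is bounded independently of $\eps$.
\end{proposition}

\begin{proof}
In case (a), Step 1 above shows that $\|W\|\to0$ as $\alpha\to0$. Hence $C_W\to0$
by Lemma~\ref{calculus}(iii), uniformly in $\beta$. Moreover,
\[
  w^{4/5}\leq\la r\ra^{-2}+(\beta\la r\ra^{-2})^{2/3}\leq2\la r\ra^{-2}+\beta\VC .
\]
In case (b), $C_W$ is bounded uniformly in $\beta$ and we use \eqref{largebeta}.

In case (c), $W$ is fixed and we let $\delta\to0$. Put
$V_R=\sum_{i<j}(R^2+|x_i-x_j|^2)^{-1/2}$ and let $\psi\in\Ran1(h<\delta)$. We have
$h\geq cV_R$ and $|\nabla V_R^{1/2}|^2\leq CV_R^2/R$. For a large fixed $R$, the IMS
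formula therefore gives
\begin{equation}\label{barrier}
    \|V_R\psi\|^2\leq C\,\mathrm{Re}\la V_R\psi,h\psi\ra .
\end{equation}
Write $h\psi=\delta\rho(h/\delta)\psi$ with a fixed $\rho\in C_0^\infty(\RR)$. By the
Helffer--Sj\"ostrand formula, the $k$-fold commutators of $\rho(h/\delta)$ with $X$
are $O(\delta^{-k})$. Lemma~\ref{calculus}(i), with cubes of side $1/\delta$, yields
$\|V_{1/\delta}^{1/2}h\psi\|\leq C\delta\|V_{1/\delta}^{1/2}\psi\|$. Distinguishing
the regions $r\leq1/\delta$ and $r>1/\delta$, we also see that
\[
   V_R\leq C\big(\delta^{-1/2}V_R+V_{1/\delta}^{1/2}\big)V_{1/\delta}^{1/2}.
\]
We insert both bounds in \eqref{barrier} and obtain
$\|V_R\psi\|\leq C\delta^{1/2}\|V_R^{1/2}\psi\|$ for $\delta\leq1/R$. Since
$w^{2/5}\leq CV_R^{4/5}$, H\"older's inequality gives
\[
   \|w^{2/5}\psi\|\leq C\delta^{3/10}\|V_R^{1/2}\psi\| .
\]
As $Z$ is regular, the same bound holds for $\varphi=Z^*(\psi,0)$.
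\end{proof}

\section{Completeness of the wave operators}

In this section we prove Theorem~\ref{main}. We consider $t\to+\infty$. The other
limit is treated in the same way after complex conjugation.

Let $L$ be the Legendre transform of $T$. Then $q=\nabla L$ is the inverse of
$\nabla T$, and $L(\xi)=\sum_j(c_3\xi_j^2+c_4+L_0(\xi_j))$ with
$L_0\in C_0^\infty(\RR^3)$. Put
\[
    S=tL(X/t),\qquad\pi=p-q(X/t)=e^{iS}pe^{-iS}.
\]
The last expression and Hardy's inequality show that
\begin{equation}\label{hardy}
     r^{-2}\leq C\pi^2 .
\end{equation}
We fix $\kappa=1/100$ and $\nu=2\kappa$.

\begin{proposition}\label{propagation}
Suppose $\alpha_0$, $1/U_0$ and $\delta_0$ are small enough. Then, for $\varphi$ in
a dense subspace of $\Ran1(\he<\delta)$, the solution
$\varphi_t=e^{-it\he}\varphi$ satisfies, for large $t$,
\[
   \|\pi\varphi_t\|^2\leq Ct^{-1+\kappa},\qquad
   \|1(r\leq t^{1-\nu})\varphi_t\|^2\leq Ct^{-\kappa}.
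\]
\end{proposition}

\begin{proof}
Take $\varphi=\rho(\he)\varphi_0$ with $\rho\in C_0^\infty(-\infty,\delta)$ and a
Schwartz function $\varphi_0$. The operator $e^{-it\he}\rho(\he)$ is regular, so
$\varphi_t$ is a smooth vector for $X$ and $D$. This justifies the computations
below. We write $\la\cdot\ra$ for expectations in $\varphi_t$ and define
\[
   m(t)=\la t\he-D+S\ra,\qquad y(t)=\la\pi^2+\beta\VC\ra .
\]
Let $\Op$ denote the Weyl quantization of symbols in $(\xi,p)$, where $\xi$ stands
for $X/t$. With $q=q(\xi)$, consider
\begin{align*}
   k_1&=T(p)-T(q)-\nabla T(q)\cdot(p-q),\\
   k_2&=T(q)-T(p)-\nabla T(p)\cdot(q-p).
\end{align*}
By Taylor's formula and \eqref{mu}, both symbols have the form
$(p-q)\cdot Q\,(p-q)$, where the matrix $Q$ has bounded derivatives and
$\mu_-\leq Q\leq\mu_+$. Thus Lemma~\ref{garding} applies to them.

Since $k_1=T(p)-\xi\cdot p+L(\xi)$, we have
\begin{equation}\label{m}
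    m(t)=t\,\la\Op(k_1)+\beta\VC+W\ra .
\end{equation}
Next, $i[h_0,D]=p\cdot\nabla T(p)+\beta\VC$ and $\partial_tS=-T(q(X/t))$. The third
derivatives of $T$ and $L$ are bounded, so
$i[h_0,S]=\Op(\nabla T(p)\cdot q)+O(t^{-2})$. The Coulomb potential therefore
cancels in the derivative of $m$, and
\begin{equation}\label{dm}
    m'(t)=-\la\Op(k_2)\ra+\la W-i[W,D]+i[W,S]\ra+O(t^{-2}).
\end{equation}

We now estimate the terms containing $W$. Clearly $|\la W\ra|$ and $|\la[W,D]\ra|$
are at most $C_W\|w^{2/5}\varphi_t\|^2$. In $[W,S]$ we use the Leibniz rule for the
quadratic part of $L$. For $L_0$ we use its Fourier representation and the bound
$\|w^{-2/5}[W,e^{ik\cdot X}]w^{-2/5}\|\leq CC_W|k|$. This gives
\[
  |\la[W,S]\ra|\leq CC_W\|w^{2/5}\varphi_t\|
  \big(\|w^{2/5}\varphi_t\|+\|w^{2/5}(X/t)\varphi_t\|\big).
\]
Since $|\xi|\leq C|q(\xi)|$, the last norm is at most
$C\|\pi\varphi_t\|+C\|w^{2/5}p\varphi_t\|$. By \eqref{lowmom} we have
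$p\varphi_t=p\rho_0(h_0)\varphi_t$ for a fixed $\rho_0\in C_0^\infty(\RR)$, and
$p\rho_0(h_0)$ is regular. Hence $\|w^{2/5}p\varphi_t\|\leq C\|w^{2/5}\varphi_t\|$.
By Proposition~\ref{Wsmall} and \eqref{hardy}, all terms containing $W$ are thus
bounded by an arbitrarily small multiple of $y(t)$.

Together with Lemma~\ref{garding}, we conclude that for any given $\eps>0$, a
suitable choice of $\alpha_0$, $U_0$, $\delta_0$, and large $t$,
\begin{gather}
  ct\,y-C/t\ \leq\ m\ \leq\ t\la\mu_+\pi^2+\beta\VC\ra+\eps t\,y+C/t,\label{mbounds}\\
  m'\ \leq\ -\mu_-\la\pi^2\ra+\eps y+C/t^2.\label{dmbound}
\end{gather}
Here $c>0$ is independent of $\eps$.

If $\beta>0$, then \eqref{mbounds} and \eqref{dmbound} give
$m'\leq\eps m/(ct)+C/t^2$. For $\eps\leq c\kappa$ it follows that $m\leq Ct^\kappa$,
and so $y\leq Ct^{-1+\kappa}$. Both assertions follow, because
$1(r\leq t^{1-\nu})\leq t^{1-\nu}\VC$.

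If $\beta=0$, we are in case (a), where $\mu_\pm$ are close to $\frac12$. Now
$y=\la\pi^2\ra$, and we obtain
\[
    m'\leq-\frac{\mu_--\eps}{\mu_++\eps}\,\frac mt+\frac C{t^2}.
\]
For small $\alpha_0$ and $\eps$ the first fraction lies in $[1-\kappa,1)$. Hence
$m\leq Ct^{-1+\kappa}$ and $\la\pi^2\ra\leq Ct^{-2+\kappa}$. The second assertion
then follows from \eqref{hardy}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main}}]
Write $\mathsf v=\nabla T(p)$ for the velocity operator.

\emph{Step 1.} Let $\varphi$ be as in Proposition~\ref{propagation}. We show that
$\UD(t)^*\varphi_t$ converges. Let $\tau$ be large. Choose a smooth function
$0\leq\theta\leq1$ on $\RR^{3N}$ that equals one on
$\{r(\xi)\geq\tau^{-\nu},\,|\xi|\leq\tau^\nu\}$, is supported in
$\{r(\xi)\geq\tau^{-\nu}/2,\,|\xi|\leq2\tau^\nu\}$, and satisfies
$\partial^\gamma\theta=O(\tau^{\nu|\gamma|})$. By Proposition~\ref{propagation} and
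Lemma~\ref{garding},
\begin{equation}\label{velocity}
   \|(X/\tau-\mathsf v)\varphi_\tau\|\leq C\tau^{-(1-\kappa)/2}.
\end{equation}
In particular $\|(X/\tau)\varphi_\tau\|$ is bounded. Using both results once more,
we get
\[
   \varphi_\tau=\theta(X/\tau)\varphi_\tau+O(\tau^{-\kappa/2})
   =\theta(\mathsf v)\varphi_\tau+O(\tau^{-\kappa/2}).
\]
By \eqref{velocity} we also have
$\|Xe^{i\tau T(p)}\varphi_\tau\|\leq C\tau^{(1+\kappa)/2}$. For $\tau\leq t\leq2\tau$
define
\[
   \omega_t=e^{-itT(p)-i\beta\ln(t/\tau)\VC(\mathsf v)}\,\theta(\mathsf v)\,
   1(|X|\leq\tau^{3/4})\,e^{i\tau T(p)}\varphi_\tau .
\]
Then $\omega_\tau=\varphi_\tau+O(\tau^{-\kappa/2})$, the vector $\UD(t)^*\omega_t$ does
not depend on $t$, and $\|(X/t-\mathsf v)\omega_t\|\leq C\tau^{-1/4}$.

Suppose that $r(X)\leq\tau^{1-\nu}/4$, $|X'|\leq\tau^{3/4}$ and
$\nabla T(p)\in\supp\theta$. Then $|X-X'-t\nabla T(p)|\geq c\tau^{1-\nu}$. Each
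$p$-derivative of $e^{-i\beta\ln(t/\tau)\VC(\mathsf v)}\theta(\mathsf v)$ costs at
most a factor $C\tau^{2\nu}$. Repeated integration by parts in $p$ therefore shows
that the $H^1$-norm of $\omega_t$ on $\{r\leq\tau^{1-\nu}/4\}$ is
$O(\tau^{-\infty})$. In the identity
\[
  (i\partial_t-\he)\omega_t=\frac\beta t\big(\VC(\mathsf v)-\VC(X/t)\big)\omega_t-W\omega_t
\]
we may thus replace $\VC(\xi)$ by a smooth function that agrees with it for
$r(\xi)\geq\tau^{-\nu}/16$ and whose derivatives of order $k$ are
$O(\tau^{\nu(k+1)})$. By Lemma~\ref{garding} the first term is then
$O(\tau^{-5/4+2\nu})$. The second term is $O(\tau^{-3/2})$ by the decay of $W$.
Duhamel's formula gives $\varphi_t=\omega_t+O(\tau^{-\kappa/2})$, and so
\[
   \sup_{\tau\leq t\leq2\tau}\|\UD(t)^*\varphi_t-\UD(\tau)^*\varphi_\tau\|
   \leq C\tau^{-\kappa/2}.
\]
This is summable over dyadic $\tau$, which proves convergence.

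\emph{Step 2.} Conversely, let $\hat\varphi$ be smooth and compactly supported in
$\{r(\nabla T(p))>0\}$. Such vectors are dense in $\cH_0$. The estimates of Step 1
apply to $\omega_t=\UD(t)\varphi$ and show that $\|(i\partial_t-\he)\omega_t\|$ is
integrable at infinity. Hence
\[
   \Omega_{\mathrm{eff}}=\operatorname*{s-lim}_{t\to\infty}e^{it\he}\UD(t)
\]
exists and is isometric. It intertwines $\he$ and $T(p)$, because
$\UD(t+s)\UD(t)^*\to e^{-isT(p)}$ strongly. By Step 1 its closed range contains
$\Ran1(\he<\delta)$. It is therefore unitary from $\Ran1(T(p)<\delta)$ onto
$\Ran1(\he<\delta)$.

\emph{Step 3.} It remains to show that $\Omega_+=G^*Z\Omega_{\mathrm{eff}}$, where we
identify $\cH\oplus0$ with $\cH$. Let $\varphi\in\Ran1(T(p)<\delta)$ be as in
Step 2, and let $\omega_t=\UD(t)\varphi$. By Theorem~\ref{reduction},
\[
   e^{-ith}Z\Omega_{\mathrm{eff}}\varphi=Z\omega_t+o(1).
\]
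The family $\omega_t$ is separated. Since $\VC\omega_t\to0$, we have
$(1-\chi(h_0))\omega_t\to0$. Hence $Z\equiv\hat J_1$ and Lemma~\ref{separated}(i)
give $Z\omega_t=\hat J\omega_t+o(1)=J\omega_t+o(1)$.

Finally, $G^*J\omega_t=\cJ\omega_t+o(1)$. Indeed, if $f$ and the clouds $\psi(P)$
are restricted to a ball of radius $R$, then $G\cJ=J$ holds exactly on
$\{r>2R\}$, because different electrons then involve orthogonal phonon modes. By
Lemma~\ref{regular}(ii), the restriction changes both sides by $o(1)$ in norm as
$R\to\infty$. Thus
$e^{it(H_N-NE_1)}\cJ\omega_t\to G^*Z\Omega_{\mathrm{eff}}\varphi$. As $\cJ$ is
bounded on $\Ran1(T(p)<\delta)$, this extends to all $\varphi$ in that space. The
theorem now follows from Step 2 and Theorem~\ref{reduction}.
\end{proof}

\appendix
\section{Auxiliary Results}

We call a weight $\varrho>0$ temperate if
$\varrho(X)\leq C\la X-X'\ra^C\varrho(X')$. The weights $w_0$ and $w$ are temperate,
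uniformly in $\beta$.

\begin{lemma}\label{calculus}
\begin{enumerate}
\item[(i)] Products, adjoints and bounded inverses of regular operators are
regular, and so are smooth functions of self-adjoint ones. If all iterated
commutators of a bounded operator $a$ with $X$ are bounded, then
$\|1_na1_m\|\leq C_k\la n-m\ra^{-k}$ for all $k$. For temperate $\varrho$, the
operator $\varrho a\varrho^{-1}$ is then bounded, and $\|1_nR\|\leq\varrho(n)$
implies $\|1_naR\|\leq C\varrho(n)$.
\item[(ii)] If $a\equiv0$ and $b$ is regular, then $a^*$, $ab$ and $ba$ are
$\equiv0$. If $a_1,a_2$ are regular and self-adjoint and $a_1b\equiv ba_2$, then
$F(a_1)b\equiv bF(a_2)$ for smooth $F$.
\item[(iii)] Let $a\equiv0$, and let $\theta_1,\theta_2\geq0$ with
$\theta_1+\theta_2<1$. If $b$ is $a$, $[a,X]$ or $[a,D]$, then
$\|w^{-\theta_1}bw^{-\theta_2}\|\leq C\|a\|^\gamma$ for some $\gamma>0$.
\end{enumerate}
All constants depend only on the bounds in the hypotheses.
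\end{lemma}

\begin{proof}
The first sentence of (i) follows from the Leibniz rule and from the formula
$F(a)=\int\check F(s)e^{isa}ds$, where we may assume $F\in C_0^\infty$. The
off-diagonal decay is a standard consequence of the commutator bounds. The
remaining claims of (i) follow by summing over cubes and by Schur's test.

For (iii) we take a weighted geometric mean of the three bounds
\[
  \|1_na1_m\|\leq\min\big\{\|a\|,\ C_\theta w(n)^\theta,\ C_k\la n-m\ra^{-k}\big\}
\]
and apply Schur's test. This proves the claim for $b=a$. Let $a(s)$, $|s|\leq1$, be
the conjugate of $a$ by $e^{isD}$ or by $e^{isX_j}$, where $X_j$ is a component of
$X$. The conjugation changes $w$ by a bounded factor, so $a(s)$ obeys the same three
bounds. All derivatives of $s\mapsto1_na(s)1_m$ are bounded. By the
Landau--Kolmogorov inequality, its first derivative at zero is at most
$C_k\sup_s\|1_na(s)1_m\|^{1-1/k}$. For large $k$ this proves the claim for the
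commutators.

The first part of (ii) follows from (i) and (iii). For the second part we use
\[
  e^{isa_1}b-be^{isa_2}=i\int_0^se^{is'a_1}(a_1b-ba_2)e^{i(s-s')a_2}\,ds' .\qedhere
\]
\end{proof}

\begin{lemma}\label{regular}
\begin{enumerate}
\item[(i)] Let $H$ be $h$, $h_0$, or the sum of $h_0$ and a regular self-adjoint
operator. For $z$ in a bounded set, $\Lambda(H-z)^{-1}\Lambda$ is regular, with bounds
that are polynomial in $|\mathrm{Im}\,z|^{-1}$. If $F$ is smooth and vanishes near
$+\infty$, then $F(H)$ and $pF(H)$ are regular, and $\cN F(h)$ is bounded. The
bounds are uniform in $\beta\geq0$.
\item[(ii)] For every $b>0$, the operators $e^{b\cN}J_1$ and
$e^{b\cN}pJ_1\zeta(p)$ are regular, and $e^{b\cN}\psi(P)$ is smooth in $P$. In
particular $J$, $J^\flat$ and $\Lambda J^\flat$ are regular.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The form $h+C$ is equivalent to $1+p^2+\cN+\beta\VC$, uniformly in $\beta$.
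Conjugation by $e^{ik\cdot X}e^{isD}$ shifts and rescales $p$, rescales $\VC$, and
dilates $u$ and $f$. The conjugated form is thus smooth in $(k,s)$, with derivatives
bounded by the form itself. The same holds for the other choices of $H$. We
differentiate the conjugated resolvent and use the Helffer--Sj\"ostrand formula.
Finally, conjugating $H_N$ by $(\cN+1)^{1/2}$ changes it by an infinitesimally form
bounded term. Hence $\cN(H_N+C)^{-2}$ is bounded, and $G$ preserves the domain of
$\cN$.

(ii) Let $D_f$ generate the dilations of the phonons. The forms
$e^{isD_f}H(P)e^{-isD_f}$ have a common domain and are smooth in $(s,P)$. Hence so is
the eigenprojection, and therefore so is $e^{isD_f}\psi(P)$. To insert the weight,
put $M_R=R\,1(\cN\leq R)$ and write
\[
    \psi(P)=(H(P)+M_R-E(P))^{-1}M_R\,\psi(P).
\]
Conjugation by $e^{b\cN}$ replaces $\Phi(v)$ by $e^ba^*(v)+e^{-b}a(v)$, which is still
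infinitesimally form bounded. For large $R$ the conjugated operator is therefore
coercive. Thus $e^{b\cN}e^{isD_f}\psi(P)$ is smooth in $(s,P)$, with values in the
form domain, for every $b$. This property is preserved by $e^{a^*(f)-a(f)}$, since
$f$ is a smooth vector for dilations in $H^1$.

Conjugating \eqref{J1} by $e^{ik\cdot x}e^{isD}$ shifts and rescales $P$ and dilates
the phonons in $\psi(P)$. This proves the claims about $J_1$. For $e^b\geq\sqrt N$,
the operator $I\exp(-b\sum_j\cN^{(j)})$ is a contraction that commutes with $X$, $p$
and $D$. This proves the last claim.
\end{proof}

\begin{lemma}\label{garding}
Let $Q(\xi,p)$ be a real symmetric matrix with bounded derivatives and
$\mu_-\leq Q\leq\mu_+$. For every $\eps>0$ and large $t$,
\[
  (\mu_--\eps)\pi^2-Ct^{-2}\leq\Op\big((p-q)\cdot Q\,(p-q)\big)\leq(\mu_++\eps)\pi^2+Ct^{-2}.
\]
Moreover, $\|(X/t-\mathsf v)\varphi\|\leq C\|\pi\varphi\|+Ct^{-1}\|\varphi\|$. If
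$|\partial^\gamma\theta|\leq C_\gamma t^{\nu|\gamma|}$ for all $\gamma$, then
\[
  \|(\theta(X/t)-\theta(\mathsf v))\varphi\|\leq
  Ct^\nu\|(X/t-\mathsf v)\varphi\|+Ct^{2\nu-1}\|\varphi\|.
\]
\end{lemma}

\begin{proof}
The map $\Op$ is the semiclassical Weyl quantization with parameter $1/t$. We use
the composition formula, the Calder\'on--Vaillancourt theorem and G{\aa}rding's
inequality \cite[Chapter 4]{Zw}. Since $q$ is a gradient, the components of $p-q$
Poisson commute. The composition formula therefore gives
\[
  \big|\la\varphi,[\Op((p-q)\cdot Q\,(p-q))-\pi\cdot\Op(Q)\pi]\varphi\ra\big|
  \leq Ct^{-1}\|\pi\varphi\|\|\varphi\|+Ct^{-2}\|\varphi\|^2 .
\]
By G{\aa}rding's inequality, $\mu_--\eps/2\leq\Op(Q)\leq\mu_++\eps/2$ for large $t$.
This proves the first claim.

For the other claims we write $\xi-\nabla T(p)=b_1\,(p-q)$ and
$\theta(\xi)-\theta(\nabla T(p))=t^\nu b_2\cdot(\xi-\nabla T(p))$ by Taylor's formula.
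The derivatives of order $k$ are $O(1)$ for $b_1$ and $O(t^{\nu k})$ for $b_2$. Since
$\nu<\frac12$, both symbols quantize to uniformly bounded operators. The errors of
composition are $O(t^{-1})$ and $O(t^{2\nu-1})$, respectively.
\end{proof}

\end{document}
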